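\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\KK{\mathbb{K}}
\def\LL{\mathbb{L}}
\def\OO{\mathcal{O}}
\def\DD{\mathcal{D}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Conv}{Conv}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\title{Duality for weighted linear matroid parity\\
and a linear description of\\ the matroid parity polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the maximum degree of minors of the symbolic matrix
\[
A[c]:=\sum_{k=1}^m (a_kb_k^{\top}-b_ka_k^{\top})\,t^{c_k}x_k,
\]
where $a_k,b_k$ are vectors over a field $\KK$, $c_k$ are integer weights, and
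all variables commute. This degree is twice the optimal value of weighted linear
matroid parity. Hirai, Iwamasa, Oki, and Soma (2023) proved a duality theorem for
its noncommutative counterpart, which describes the fractional relaxation.
We prove a duality theorem for the commutative problem itself. The optimal value
is the length of a shortest Steiner tree in a Euclidean building, where length is
measured by minors of even order. An optimal tree is specified by one weighted
flag and a forest of odd-dimensional subspaces. The formula extends the
min-max theorems of Edmonds and Cunningham--Marsh for weighted matching, and
of Lov\'asz for unweighted matroid parity.
As applications, we obtain a complete linear description of the linear matroid
parity polytope over any field, and show that its facets can have exponentially
large coefficients, already for graphic matroids.
\end{abstract}

Keywords: Linear matroid parity, matroid matching polytope, min-max theorem,
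Pfaffian, Edmonds' problem, Euclidean building.\\

MSC classifications: 90C27, 90C57, 05B35

\section{Introduction}
Edmonds' work on matching~\cite{Edmonds65} and matroid
intersection~\cite{Edmonds70} set a standard for what it means to understand a
combinatorial optimization problem. One asks for a polynomial-time algorithm,
a min-max formula for arbitrary weights, and linear inequalities
describing the convex hull of the solutions.
The classical common generalization of these two problems (for linear matroids) is
{\em linear matroid parity}, also called {\em linear matroid matching}.
Its input is a family ${\cal H}$ of $2$-dimensional subspaces
$H_k=\langle a_k,b_k\rangle$ of $\KK^n$ $(k=1,\ldots,m)$, called {\em lines}.
A {\em matching} is a set $M$ of indices with $\dim\sum_{k\in M}H_k=2|M|$.
For $c\in\ZZ^m$, put
\[
\nu(c):=\max\{c(M)\mid M:\mbox{matching}\},\qquad
MP({\cal H}):=\Conv\{\one_M\mid M:\mbox{matching}\}.
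\]
For unit weights, Lov\'asz~\cite{Lovasz80} found a min-max formula and a
polynomial-time algorithm. For general weights, a polynomial-time algorithm came
more than thirty years later, in the work of Iwata and Kobayashi~\cite{IK};
another was announced by Pap~\cite{Pap}.
The other two parts of Edmonds' standard have been missing.
To the best of our knowledge, no weighted extension of Lov\'asz's formula, and
no system of inequalities describing the {\em matroid parity polytope}
$MP({\cal H})$ in its own variables, has been known.

The problem has an algebraic form~\cite{Lovasz79}. The maximum degree in $t$ of a
minor of
\begin{equation}\label{eqn:Ac}
A[c]:=\sum_{k=1}^m (a_kb_k^{\top}-b_ka_k^{\top})\,t^{c_k}x_k
\end{equation}
is $2\nu(c)$. Hence it is a weighted case of {\em Edmonds' problem} on the
rank of a symbolic matrix.
If the variables $x_k$ do not commute, a general duality theory is available.
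Hirai~\cite{Hirai19} and Hirai, Iwamasa, Oki, and Soma~\cite{HIOS} expressed the
maximum degree of minors as a minimum over the points of a Euclidean building.
This settles the commutative problem whenever the two degrees agree, as they do for
linear matroid intersection. For (\ref{eqn:Ac}) they disagree, already on a
triangle. It is shown in \cite{HIOS} that the noncommutative degree
is twice the optimum over Vande Vate's {\em fractional} matroid matching
polytope~\cite{VandeVate}.

This paper supplies the duality theorem for the commutative problem, and with
it the polytope. Two changes to the noncommutative formula suffice.
The single point of the building is replaced by a {\em tree} of points, and
only minors of {\em even} order are used to measure distance.
Section~\ref{sec:prelim} collects facts on degrees of Pfaffians.
In Section~\ref{sec:main}, we first treat matrices whose coefficients are
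arbitrary alternating matrices of rank two over $\KK(t)$, and prove the Steiner tree
formula (Theorem~\ref{thm:steiner}). We then sharpen it for $A[c]$ to
(Theorem~\ref{thm:blossom})
\begin{equation}\label{eqn:intro}
\nu(c)=\min\ \sum_{i=1}^n y_i+\sum_{\beta} z_\beta\,\frac{\dim F_\beta-1}{2}.
\end{equation}
Here $y$ is a flag with nonnegative integer weights, the $F_\beta$ are
odd-dimensional subspaces arranged in a forest with fewer than $2m$ nodes,
$z_\beta\in\ZZ_+$, and there is one covering constraint for each line.

Section~\ref{sec:applications} contains the polyhedral consequences.
Theorem~\ref{thm:polytope} describes $MP({\cal H})$, and the convex hull of the
matchings of any fixed size.
The inequalities are more involved than those for matching, matroid intersection,
and fractional matroid matching, whose coefficients are $0$, $1$, or $2$.
Theorem~\ref{thm:facet} shows that this cannot be avoided: two nonzero
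coefficients of a facet can have ratio $2^{\Omega(m)}$.

All results hold over every field. The proofs use only linear algebra, and
rely on neither Lov\'asz's theorem nor the Iwata--Kobayashi algorithm.
We do not claim a new polynomial-time algorithm.

\paragraph{Related work and literature.}
The algorithm of \cite{IK} also rests on the degree of a Pfaffian, and it ends with
a proof of optimality. That proof is attached to the current parity base and to
auxiliary vectors created during the run. The dual solutions in
(\ref{eqn:intro}) refer to no primal solution, and this is why they yield valid
inequalities.
On the fractional side, Gijswijt and Pap~\cite{GP} gave a weighted algorithm, and
Oki and Soma~\cite{OkiSoma} found the link with noncommutative rank.
Hirai~\cite{Hirai26} compares the commutative and noncommutative polytopes of a
general symbolic matrix.

Several ideas in our proof have predecessors.
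The induction either finds a vector covered by all optimal matchings, splits the
instance, or finds an odd set. This is the pattern of Lov\'asz's
proof~\cite{Lovasz80}, and of Schrijver's proof~\cite{Schrijver83} of the
Cunningham--Marsh formula~\cite{CM}.
Reading the decomposition from the skew-symmetric matrix at a generic point
follows Geelen and Iwata~\cite{GI} in the unweighted case.
Lowering a degree by successive changes of basis is the method of
Murota~\cite{Murota95} and Hirai~\cite{Hirai19}.
The main new step is the splitting lemma (Lemma~\ref{lem:split}),
which controls all orders in $t$ at once.

\paragraph{Notation.}
We write $[n]:=\{1,\ldots,n\}$, $e_i$ for the $i$-th unit vector,
$\one_X$ for the incidence vector of a set $X$, $\one_r:=\one_{[r]}$, and $\one$ for the
all-one vector. For $\alpha\in\frac12\ZZ^n$, the diagonal matrix with entries
$t^{\alpha_i}$ is $(t^\alpha)$.

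For a field $\LL$, the degree of $f/g\in\LL(t)$ is $\deg f-\deg g$, and
$\deg0=-\infty$. The elements of degree at most $0$ form a discrete valuation
ring $\LL(t)^-$. A vector or matrix over this ring is {\em proper}.
A proper matrix with a proper inverse is {\em biproper}.
Rational functions are expanded in descending powers of $t$. For proper $v$,
we write $\bar v$ for its coefficient of $t^0$.
The maximum degree of an $\ell\times\ell$ minor of $B$ is $\delta_\ell(B)$, with
$\delta_0(B):=0$ and $\delta_{\max}(B):=\max_\ell\delta_\ell(B)$. By the
Cauchy--Binet formula, $\delta_\ell(BB')\le\delta_\ell(B)+\delta_\ell(B')$, and
$\delta_\ell$ is unchanged by multiplication with biproper matrices.

For variables $x_k$ $(k\in E)$ and $C\subseteq E$, put
$\LL_C:=\KK(x_k\mid k\in C)$ and $x^C:=\prod_{k\in C}x_k$.
A rational function that does not involve $x_k$ for any $k\notin C$ lies in $\LL_C$.
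A subspace of $\LL_E^n$ is {\em defined over} a subfield if it has a basis with entries
in that subfield. Since the reduced echelon basis is unique, a subspace defined over
$\LL_{E\setminus\{k\}}$ for each $k\notin C$ is defined over $\LL_C$.

\section{Pfaffians and their degrees}\label{sec:prelim}
In this section $\LL$ is any field and $\OO:=\LL(t)^-$.

\subsection{Exterior algebra}
We work in the exterior algebra of $\LL(t)^n$, with basis $e_J$ $(J\subseteq[n])$.
An alternating matrix $B$ is identified with $\sum_{i<j}B_{ij}\,e_i\wedge e_j$, so
that $ab^\top-ba^\top$ becomes $a\wedge b$.
A matrix $P$ induces an algebra homomorphism $P_*$, and $P_*B=PBP^\top$.
For a vector $\eta$, let $\iota_\eta$ be the antiderivation with
$\iota_\eta v=\eta^\top v$ on vectors. Put
\[
\exp B:=\sum_{|J|\ {\rm even}}\Pf(B[J])\,e_J ,
\]
where $B[J]$ is the principal submatrix. Then
\begin{gather}
\exp(B+B')=\exp B\wedge\exp B',\qquad \exp(a\wedge b)=1+a\wedge b,\label{eqn:exp}\\
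P_*\exp B=\exp P_*B,\qquad \iota_\eta\exp B=-(B\eta)\wedge\exp B.\label{eqn:iota}
\end{gather}
In characteristic zero these follow from $\exp B=\sum_j B^{\wedge j}/j!$.
They are polynomial identities over $\ZZ$, and so hold over every field.

For a multivector $\omega\neq0$, let $\deg\omega$ be the maximum degree of its
coordinates, and let $\lc\omega$ be its coefficient of $t^{\deg\omega}$.
We have $\deg(\omega\wedge\omega')\le\deg\omega+\deg\omega'$, with equality if and
only if $\lc\omega\wedge\lc\omega'\ne0$. In that case this product is
$\lc(\omega\wedge\omega')$.
If $T$ is biproper, then $\deg T_*\omega=\deg\omega$ and
$\lc T_*\omega=\bar T_*\lc\omega$.

\subsection{Normal form}
Every alternating matrix $B$ over $\LL(t)$ can be written as
\begin{equation}\label{eqn:smith}
B=\sum_{j=1}^{\lfloor n/2\rfloor}s_j\,f_{2j-1}\wedge f_{2j},\qquad
\deg s_1\ge\deg s_2\ge\cdots,
\end{equation}
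where $f_1,\ldots,f_n$ is a basis of $\OO^n$. Indeed, move an entry of maximum degree
to position $(1,2)$, use it to clear the rest of the first two rows and
columns, and repeat. All multipliers in this elimination are proper.
We associate with $B$ the following objects:
\begin{gather*}
\varphi(B):=\deg\exp B,\qquad \sigma(B):=\lc\exp B,\qquad
U(B):=\{v\in\LL^n\mid v\wedge\sigma(B)=0\},\\
\Gamma(B):=\OO^n+B\OO^n,\qquad \Gamma^*(B):=\{\eta\in\OO^n\mid B\eta\in\OO^n\}.
\end{gather*}
For a finitely generated $\OO$-module $X$ with $\OO^n\subseteq X\subseteq\LL(t)^n$, put
\[
L(X):=\{0\}\cup\{\lc v\mid v\in X,\ \deg v>0\}.
\]
By the Smith--McMillan form, $X$ has a basis $t^{m_1}g_1,\ldots,t^{m_n}g_n$, where
$g_1,\ldots,g_n$ is a basis of $\OO^n$. Thus $L(X)$ is the subspace spanned by the
$\bar g_i$ with $m_i>0$. If $X$ is generated by vectors over $\LL'(t)$ for a subfield
$\LL'$, then the $g_i$ can be taken over $\LL'(t)$, and so $L(X)$ is defined over $\LL'$.

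\begin{Lem}\label{lem:normal}
Let $f_1,\ldots,f_n$ be a basis of $\OO^n$, and suppose that
\begin{equation}\label{eqn:reduced}
B=\sum_{j=1}^p s_j\,f_{2j-1}\wedge f_{2j}+B',
\end{equation}
where $\deg s_j>0$ for $j\in[p]$, and $B'$ is an $\OO$-linear combination of the
$f_i\wedge f_j$ with $i,j>2p$. Such an expression exists by {\rm(\ref{eqn:smith})}.
Then the following hold, with the argument $B$ omitted.
\begin{itemize}
\item[{\rm(1)}] $\varphi=\sum_{j\le p}\deg s_j=\frac12\delta_{\max}(B)$, and
$\sigma$ is a nonzero multiple of
$\bar f_1\wedge\cdots\wedge\bar f_{2p}\wedge\exp\bar B'$.
Hence $U=\langle\bar f_1,\ldots,\bar f_{2p}\rangle$, and $v\wedge v'\wedge\sigma=0$
if and only if $v,v'$ are linearly dependent modulo $U$.
\item[{\rm(2)}] $\Gamma=\{v\mid\deg(v\wedge\exp B)\le\varphi\}$, the module
$\Gamma/\OO^n$ has length $2\varphi$, and $L(\Gamma)=U$.
\item[{\rm(3)}] $\Gamma$ and $\Gamma^*$ are dual to each other: each consists of the
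vectors whose inner products with the other lie in $\OO$.
For every proper $b$ with $\bar b\notin U$, some $\eta\in\Gamma^*$
satisfies $\eta^\top b=1$.
\end{itemize}
\end{Lem}
\begin{proof}
By changing $f_{2p+1},\ldots,f_n$, we may assume that $B$ has the form
(\ref{eqn:smith}). Then $\exp B=\bigwedge_j(1+s_jf_{2j-1}\wedge f_{2j})$.
This gives (1), since $\exp\bar B'$ is invertible in the exterior algebra.

Put $d_{2j-1}=d_{2j}:=\deg s_j$ for $j\le p$, and $d_i:=0$ for $i>2p$.
Let $f_1^*,\ldots,f_n^*$ be the dual basis. Then
$\Gamma=\bigoplus_i\OO t^{d_i}f_i$ and $\Gamma^*=\bigoplus_i\OO t^{-d_i}f_i^*$.
The multivector $f_i\wedge\exp B$ has degree $\varphi-d_i$. It involves only those
$f_J$ for which $J$ consists of $i$ and of complete pairs $\{2j-1,2j\}$ not
containing $i$. These supports are disjoint for different $i$. Therefore
\[
\deg\Bigl(\sum_iv_if_i\wedge\exp B\Bigr)=\varphi+\max_i(\deg v_i-d_i).
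\]
This proves (2) and the first part of (3).
Finally, if $b=\sum_i\lambda_if_i$ is proper and $\bar b\notin U$, then
$\deg\lambda_i=0$ for some $i>2p$. Take $\eta:=f_i^*/\lambda_i$.
\end{proof}

\section{Maximum degrees of minors}\label{sec:main}

\subsection{Rational coefficients}
Let $B_1,\ldots,B_m$ be alternating matrices of rank two over $\KK(t)$.
For $E,M\subseteq[m]$, put
\[
B(E):=\sum_{k\in E}B_kx_k,\qquad B_M:=\bigwedge_{k\in M}B_k,
\]
and let $B:=B([m])$. By (\ref{eqn:exp}), we have
$\exp B(E)=\sum_{M\subseteq E}x^MB_M$.

\subsubsection{Duality theorem}
A {\em frame} is a matrix in $GL_n(\KK(t))\cup t^{1/2}GL_n(\KK(t))$.
If $P$ is a frame and $\omega$ is an even multivector over $\KK(t)$, then so is
$P_*\omega$. We say that $P$ {\em covers} $k$ if $P_*B_k=PB_kP^\top$ is proper.
For frames $P,Q$, define
\[
\dist(P,Q):=\max\{\delta_\ell(PQ^{-1})\mid \ell=0,2,4,\ldots\}\in\ZZ_+.
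\]
This function satisfies the triangle inequality, but it is not symmetric.
Covering and $\dist$ are unchanged if a frame is multiplied from the left by a
biproper matrix.
A {\em frame tree} is a finite rooted tree with a frame $P_u$ at each node $u$.
Its {\em length} is the sum of $\dist(P_u,P_v)$ over all edges $uv$, where $u$ is the
parent of $v$.

\begin{Thm}\label{thm:steiner}
$\frac12\delta_{\max}(B)$ is equal to the optimal value of the following problem:
\begin{eqnarray*}
\mbox{\rm(ST)}\quad{\rm Min.}&&\mbox{the length of a frame tree}\\
{\rm s.t.}&&\mbox{the frame at the root is the identity matrix $I$,}\\
&&\mbox{each $k\in[m]$ is covered by the frame at some node.}
\end{eqnarray*}
The minimum is attained by a tree with at most $2m$ nodes.
\end{Thm}

Frames modulo biproper matrices are points of the (extended) Euclidean building of
$GL_n(\KK(t))$. Thus ST asks for a shortest tree that connects a base point to $m$ given
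regions of the building. No building theory is needed below.

The proof is completed in Section~\ref{subsub:proof}. We first check
weak duality. For a frame $P$ and $E\subseteq[m]$, put
\[
\varphi_E(P):=\varphi(P_*B(E))=\max_{M\subseteq E}\deg P_*B_M\in\ZZ_+ .
\]
By Lemma~\ref{lem:normal}~(1), we have $\varphi_{[m]}(I)=\frac12\delta_{\max}(B)$.
The entries of $(PQ^{-1})_*$ are the minors of $PQ^{-1}$. Hence
\begin{equation}\label{eqn:lip}
\deg P_*\omega\le\deg Q_*\omega+\dist(P,Q)\qquad(\omega:\mbox{even}).
\end{equation}
Take a feasible tree, and assign each $k$ to one node covering it.
Let $E_u$ be the set of indices assigned to $u$ or to its descendants.
For $M\subseteq E_u$, the multivector $B_M$ is the product of the $B_{M\cap E_v}$ over
the children $v$ of $u$, and of some $B_k$ covered by $P_u$.
By (\ref{eqn:lip}),
\[
\varphi_{E_u}(P_u)\le\sum_{v:\ \mbox{\scriptsize child of }u}
\bigl(\varphi_{E_v}(P_v)+\dist(P_u,P_v)\bigr).
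\]
By induction from the leaves, $\varphi_{[m]}(I)$ is at most the length of the tree.

\subsubsection{Local analysis}\label{subsub:local}
Fix $E\subseteq[m]$ and a frame $P$. To simplify notation in this subsection,
we write $B_k$ for $P_*B_k$, which is again a matrix over $\KK(t)$.
Put $\LL:=\LL_E$, $\OO:=\LL(t)^-$, and $\Omega:=\exp B(E)$.
Let $\varphi,\sigma,U,\Gamma,\Gamma^*$ be the objects of Section~\ref{sec:prelim} for
$B(E)$. In particular, $\varphi=\varphi_E(P)$, and
\begin{equation}\label{eqn:sigma}
\sigma=\sum_{M\subseteq E:\ \deg B_M=\varphi}x^M\lc B_M .
\end{equation}
We call the pair $(E,P)$ {\em critical} if $U\cap\KK^n=\{0\}$.
In the case of a graph, this says that every vertex is missed by some optimal matching.
Since $U=L(\Gamma)$, criticality is determined by $\Gamma$.

\begin{Lem}[Vertex step]\label{lem:vertex}
Let $0\ne v\in U\cap\KK^n$, let $S\in GL_n(\KK)$ satisfy $Sv=e_i$, and put
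$R:=(t^{-e_i})S$. Then $\varphi_E(RP)\le\varphi-1$ and $\dist(P,RP)\le1$.
\end{Lem}
\begin{proof}
We have $e_i\wedge\lc S_*\Omega=0$. Hence the coordinates of $S_*\Omega$ indexed by
$J\not\ni i$ have degree at most $\varphi-1$. The matrix $(t^{-e_i})$ fixes these
coordinates, and lowers the degrees of all others by one.
The minors of $R^{-1}$ have degree at most one.
\end{proof}

\begin{Lem}[Deletion]\label{lem:delete}
If $(E,P)$ is critical and $P$ covers $k\in E$, then $(E\setminus\{k\},P)$ is critical
and $\varphi_{E\setminus\{k\}}(P)=\varphi$.
\end{Lem}
\begin{proof}
Subtracting the proper matrix $B_kx_k$ does not change $\Gamma$.
Apply Lemma~\ref{lem:normal}~(2).
\end{proof}

{\em For the rest of this subsection, suppose that $E\ne\emptyset$, that $(E,P)$ is
critical, and that $P$ covers no index in $E$.}
For $k\in E$, put $\rho_k:=\deg B_k\ge1$ and write
\[
B_k=t^{\rho_k}\,g_k\wedge h_k,
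\]
where $g_k,h_k$ are proper vectors over $\KK(t)$ with $\bar g_k\wedge\bar h_k\ne0$.
Any vector of degree $0$ in the column space of $B_k$ can serve as $h_k$.
By criticality, $\bar h_k\notin U$. We will use two facts:
\begin{eqnarray}
&&\mbox{neither $h_k\wedge\Omega$ nor $\bar h_k\wedge\sigma$ involves $x_k$,}\label{eqn:free}\\
&&\deg(g_k\wedge h_k\wedge\Omega)\le\varphi-\rho_k.\label{eqn:small}
\end{eqnarray}
The first holds because $h_k\wedge B_k=0$, and because $\bar h_k\wedge\sigma$ is the
coefficient of $t^\varphi$ in $h_k\wedge\Omega$.
The second holds because $x_kB_k\wedge\Omega=\sum_{M\ni k}x^MB_M$ is a part of $\Omega$.

Partition $E$ into {\em classes}, where $k$ and $k'$ are in the same class if
$\bar h_k$ and $\bar h_{k'}$ are parallel in $\LL^n/U$.
By (\ref{eqn:small}), the vectors $\bar g_k,\bar h_k$ are dependent modulo $U$,
so the partition does not depend on the choice of the $h_k$.
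For a class $C$, put
\[
W_C:=U+\LL\bar h_k\quad(k\in C),\qquad V_C:=\mbox{the $\LL$-span of }W_C\cap\KK^n.
\]

\begin{Lem}\label{lem:fields}
$W_C$ is defined over $\LL_{E\setminus C}$, and $U\cap V_C$ is defined over $\LL_C$.
\end{Lem}
\begin{proof}
For each $k\in C$, we have $W_C=\{v\mid v\wedge\bar h_k\wedge\sigma=0\}$.
By (\ref{eqn:free}), these equations do not involve $x_k$. This proves the first claim.

Fix $k\in C$. Define a linear functional $\lambda$ on $V_C$ by
$v\wedge\sigma=\lambda(v)\,\bar h_k\wedge\sigma$. Its kernel is $U\cap V_C$.
Let $v\in W_C\cap\KK^n$ and $k'\in E\setminus C$. Then
\[
v\wedge\bar h_{k'}\wedge\sigma=\lambda(v)\,\bar h_k\wedge\bar h_{k'}\wedge\sigma,
\qquad \bar h_k\wedge\bar h_{k'}\wedge\sigma\ne0 .
\]
By (\ref{eqn:free}) for $k'$, the scalar $\lambda(v)$ does not involve $x_{k'}$.
Thus $\lambda$ takes values in $\LL_C$ on a basis of $V_C$ contained in $\KK^n$.
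This proves the second claim.
\end{proof}

\begin{Lem}\label{lem:direct}
For each class $C$, let $X_C$ be an $\OO$-module with
$\OO^n\subseteq X_C\subseteq\Gamma$ that is generated by finitely many vectors over
$\LL_C(t)$. Then the sum of the modules $X_C/\OO^n$ is direct.
\end{Lem}
\begin{proof}
We start with an observation.
\begin{itemize}
\item[($*$)] Let $Y\subseteq Z$ be subspaces of $\LL^n$, defined over $\LL_D$ and
$\LL_{E\setminus D}$, respectively. Then $Y$ lies in the span of $Z\cap\KK^n$.
\end{itemize}
Indeed, $Y$ is spanned by vectors whose entries are polynomials in $x_k$ $(k\in D)$, and $Z$
is cut out by linear equations over $\LL_{E\setminus D}$. The monomials in $x_k$
$(k\in D)$ are linearly independent over $\LL_{E\setminus D}$. So every coefficient vector of
such a polynomial vector satisfies the equations of $Z$.

Put $L_C:=L(X_C)$. This is a subspace of $L(\Gamma)=U$ defined over $\LL_C$.
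Suppose that vectors $v_C\in X_C$, not all proper, have a proper sum.
Then their coefficients in the highest occurring degree give a nontrivial linear relation
among the $L_C$. It therefore suffices to show that the $L_C$ are independent.

Fix $C$. We have $L_C\subseteq W_C$, and so $L_C\subseteq V_C$ by
Lemma~\ref{lem:fields} and ($*$). The subspace
\[
Y:=V_C\cap\sum_{C'\ne C}L_{C'}
\]
is defined over $\LL_{E\setminus C}$. It is contained in $U\cap V_C$, which is defined
over $\LL_C$. By ($*$), it lies in the span of $U\cap\KK^n=\{0\}$.
Hence $L_C\cap\sum_{C'\ne C}L_{C'}=\{0\}$.
\end{proof}

\begin{Lem}[Splitting]\label{lem:split}
Suppose that there are at least two classes. Then $(C,P)$ is critical for every class $C$,
and $\sum_C\varphi_C(P)\le\varphi$.
\end{Lem}
\begin{proof}
We first show that for each $k$, with class $C$, there is a vector $u_k$ such that
\begin{equation}\label{eqn:uk}
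B_k=u_k\wedge h_k,\qquad u_k\in\Gamma,\qquad u_k\in\LL_C(t)^n .
\end{equation}
By Lemma~\ref{lem:normal}~(3), choose $\eta\in\Gamma^*$ with $\eta^\top h_k=1$.
Put $\lambda:=\eta^\top g_k\in\OO$ and $\Theta:=g_k\wedge h_k\wedge\Omega$.
By (\ref{eqn:iota}),
\[
\iota_\eta\Theta=(\lambda h_k-g_k)\wedge\Omega-(B(E)\eta)\wedge\Theta .
\]
Both $\eta$ and $B(E)\eta$ are proper. Hence (\ref{eqn:small}) gives
\begin{equation}\label{eqn:approx}
\deg\bigl((g_k-\lambda h_k)\wedge\Omega\bigr)\le\varphi-\rho_k .
\end{equation}
Let $k'\in E\setminus C$. Since $\bar h_k\wedge\bar h_{k'}\wedge\sigma\ne0$, some
coordinate $J$ of $h_k\wedge h_{k'}\wedge\Omega$ has degree $\varphi$.
Multiplying by the proper vector $h_{k'}$ in (\ref{eqn:approx}), we obtain
\[
\deg\left(\lambda-
\frac{(g_k\wedge h_{k'}\wedge\Omega)_J}{(h_k\wedge h_{k'}\wedge\Omega)_J}\right)\le-\rho_k .
\]
By (\ref{eqn:free}), the fraction does not involve $x_{k'}$.
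As $k'$ was arbitrary, the coefficients of $t^0,t^{-1},\ldots,t^{-\rho_k+1}$ in $\lambda$
belong to $\LL_C$. Let $\lambda'$ be the sum of these terms of $\lambda$.
Then (\ref{eqn:approx}) remains true with $\lambda'$ in place of $\lambda$.
By Lemma~\ref{lem:normal}~(2), the vector $u_k:=t^{\rho_k}(g_k-\lambda'h_k)$
satisfies (\ref{eqn:uk}).

Put $X_C:=\OO^n+\sum_{k\in C}\OO u_k$. Let $\eta$ now be any element of $\Gamma^*$.
For $k\in C$, both $u_k^\top\eta$ and $h_k^\top\eta$ lie in $\OO$, and so
\[
B_k\eta=(h_k^\top\eta)\,u_k-(u_k^\top\eta)\,h_k\in X_C .
\]
Thus $B(C)\eta\in X_C$. The sum of these vectors over all classes is
$B(E)\eta\in\OO^n$. By Lemma~\ref{lem:direct}, each $B(C)\eta$ lies in $\OO^n$.
We have shown that $\Gamma^*\subseteq\Gamma^*(B(C))$, and by duality
\[
\Gamma(B(C))\subseteq\Gamma .
\]
In particular $U(B(C))\subseteq U$, so $(C,P)$ is critical.
The module $\Gamma(B(C))$ is generated by vectors over $\LL_C(t)$.
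By Lemma~\ref{lem:direct} again, the sum of the modules $\Gamma(B(C))/\OO^n$ inside
$\Gamma/\OO^n$ is direct. Comparing lengths gives
$\sum_C2\varphi_C(P)\le2\varphi$.
\end{proof}

It remains to treat the case of a single class. Put $2p:=\dim U$. We have $p\ge1$,
since $\varphi\ge\rho_k\ge1$. By Lemma~\ref{lem:fields}, the $(2p+1)$-dimensional
space $W:=W_E$ is defined over $\KK$.

\begin{Lem}[Blossom step]\label{lem:blossom}
Suppose that $E$ is a single class.
\begin{itemize}
\item[{\rm(1)}] For $k\in E$, the multivector $\bar h_k\wedge\sigma$ is a nonzero
$\LL$-multiple of the exterior product of a basis of $W\cap\KK^n$.
\item[{\rm(2)}] Let $T$ be a biproper matrix over $\KK(t)$ with
$\bar TW=\langle e_1,\ldots,e_{2p+1}\rangle$, and put
$R:=(t^{\frac12\one-\one_{2p+1}})\,T$.
Then $(E,RP)$ is critical, $\varphi_E(RP)=\varphi-p$, and $\dist(P,RP)=p$.
\end{itemize}
\end{Lem}
\begin{proof}
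(1). The multivectors $\bar h_k\wedge\sigma$ $(k\in E)$ are nonzero and proportional
to each other. By (\ref{eqn:free}), the ratio of two of their coordinates involves no
variable. Thus $\bar h_k\wedge\sigma=\gamma\tau$, where $\gamma\in\LL$ and $\tau$ is a
multivector over $\KK$.
By (\ref{eqn:sigma}), the part of $\bar h_k\wedge\sigma$ in the $(2j+1)$-st exterior power
is zero or homogeneous of degree $j$ in $x$.
Since $\gamma$ cannot be homogeneous of two degrees, only one part is nonzero.
By Lemma~\ref{lem:normal}~(1), this is the part with $j=p$, and it is the exterior product
of a basis of $W$.

(2). Write $B(E)$ as in (\ref{eqn:reduced}). By changing $f_{2p+1},\ldots,f_n$, we may
assume that $W=\langle\bar f_1,\ldots,\bar f_{2p+1}\rangle$.
Write $B'=\sum_{2p<i<j}\theta_{ij}f_i\wedge f_j$.
By (1), the multivector $\bar f_{2p+1}\wedge\sigma$ has no part in the $(2p+3)$-rd exterior power.
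That is, $\bar f_1\wedge\cdots\wedge\bar f_{2p+1}\wedge\bar B'=0$, or equivalently,
\begin{equation}\label{eqn:theta}
\deg\theta_{ij}\le-1\qquad(2p+1<i<j).
\end{equation}
Put $f_i':=t^{1/2}Rf_i$ for $i\le2p+1$, and $f_i':=t^{-1/2}Rf_i$ for $i>2p+1$.
For $i\le 2p+1$, the last $n-2p-1$ coordinates of $Tf_i$ have negative degree.
Hence all $f_i'$ are proper. Their determinant has degree $0$, so they form a basis of $\OO^n$.
In this basis,
\[
R_*B(E)=\sum_{j\le p}t^{-1}s_j\,f'_{2j-1}\wedge f'_{2j}
+\sum_{j>2p+1}\theta_{2p+1,j}\,f'_{2p+1}\wedge f'_j
+\sum_{2p+1<i<j}t\,\theta_{ij}\,f'_i\wedge f'_j .
\]
The last two sums are proper by (\ref{eqn:theta}). By Lemma~\ref{lem:normal}~(1),
we obtain $\varphi_E(RP)=\sum_{j\le p}(\deg s_j-1)=\varphi-p$ and
$U(R_*B(E))\subseteq\langle\bar f'_1,\ldots,\bar f'_{2p}\rangle$.

For $i\le2p$, setting the last $n-2p-1$ coordinates of $\bar f'_i$ to zero gives
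$\bar T\bar f_i$. Hence this projection maps $\langle\bar f'_1,\ldots,\bar f'_{2p}\rangle$
injectively onto $\bar TU$, which contains no nonzero vector of $\KK^n$.
Thus $(E,RP)$ is critical.

Finally, up to a biproper factor, $R^{-1}$ is diagonal, with $2p+1$ exponents equal to
$\frac12$ and the others equal to $-\frac12$. The largest sum of an even number of
these exponents is $p$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:steiner}}\label{subsub:proof}
We construct a feasible tree of length at most $\varphi_{[m]}(I)$.
Start with $P:=I$. As long as $([m],P)$ is not critical, attach the child $RP$ given by
Lemma~\ref{lem:vertex} and move to it. Each step has length at most one, and decreases the
nonnegative integer $\varphi_{[m]}$ by at least one.
So we reach a critical pair, and it suffices to prove the following.
\begin{quote}
If $(E,P)$ is critical, then there is a frame tree with root $P$ that covers all $k\in E$
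and has length at most $\varphi_E(P)$.
\end{quote}
We use induction on $|E|+\varphi_E(P)$. For $E=\emptyset$, a single node suffices.
Otherwise we apply the first of the following operations that is possible.
\begin{description}
\item[Deletion:] If $P$ covers some $k\in E$, take the tree for
$(E\setminus\{k\},P)$, by Lemma~\ref{lem:delete}.
\item[Splitting:] If there are at least two classes, take the trees for the pairs $(C,P)$ and
identify their roots, by Lemma~\ref{lem:split}.
\item[Blossom step:] If there is one class, attach the tree for $(E,RP)$ below $P$, by
Lemma~\ref{lem:blossom}. The new edge has length $p$, and $\varphi_E$ drops by $p\geq 1$.
\end{description}
In each case the new pairs are critical, and the length is at most $\varphi_E(P)$.
Together with weak duality, this proves the min-max formula.

To bound the size, assign each $k$ to a node covering it. Repeatedly delete unassigned leaves,
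and bypass unassigned non-root nodes with one child. By the triangle inequality,
the length does not increase. What remains is the root, at most $m$ assigned nodes, and
at most $m-1$ further branching nodes. \qed

\subsection{Monomial coefficients}
We return to the matrix $A[c]$ in (\ref{eqn:Ac}), so that $B_k=t^{c_k}a_k\wedge b_k$.
Put $\omega_M:=\bigwedge_{k\in M}(a_k\wedge b_k)$. This is nonzero exactly when
$M$ is a matching. Hence $\varphi_{[m]}(I)=\nu(c)$.

\subsubsection{Duality theorem}
A {\em weighted flag} $\mu$ in $\KK^n$ is given by a basis $q_1,\ldots,q_n$ and weights
$\mu_1,\ldots,\mu_n$, all in $\ZZ$ or all in $\ZZ+\frac12$.
We identify two such data if they define the same subspaces
\[
\mu^{\ge r}:=\langle q_i\mid\mu_i\ge r\rangle\qquad(r\in\tfrac12\ZZ).
\]
For a line $H$, define the integer
\[
\mu(H):=\max\{r\mid H\cap\mu^{\ge r}\ne\{0\}\}+\max\{r\mid H\subseteq\mu^{\ge r}\}.
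\]
For a subspace $F$ of $\KK^n$, the basis of $\mu$ can be chosen to contain a basis of $F$.
For $z\in\ZZ_+$, let $\mu*(F,z)$ be obtained by adding $z/2$ to the weights of the basis
vectors in $F$, and subtracting $z/2$ from the other weights.
The result does not depend on the basis, because
\[
(\mu*(F,z))^{\ge r}=(F\cap\mu^{\ge r-z/2})+\mu^{\ge r+z/2}.
\]

A {\em blossom system} $\DD$ consists of
\begin{itemize}
\item a weighted flag $y$ with weights $y_1,\ldots,y_n\in\ZZ_+$, and
\item a rooted forest ${\cal B}$ in which each node $\beta$ carries an odd-dimensional
subspace $F_\beta$ of $\KK^n$ and a number $z_\beta\in\ZZ_+$.
\end{itemize}
It determines weighted flags $\mu_\beta$ as follows.
For a root $\beta$, put $\mu_\beta:=y*(F_\beta,z_\beta)$. For a node $\beta$ with parent
$\beta'$, put $\mu_\beta:=\mu_{\beta'}*(F_\beta,z_\beta)$. Define
\begin{eqnarray*}
w_k(\DD)&:=&\max\bigl(\{y(H_k)\}\cup\{\mu_\beta(H_k)\mid\beta\in{\cal B}\}\bigr)
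\qquad(k\in[m]),\\
b(\DD)&:=&\sum_{i=1}^ny_i+\sum_{\beta\in{\cal B}}z_\beta\,\frac{\dim F_\beta-1}{2}.
\end{eqnarray*}
These numbers are nonnegative integers.

\begin{Thm}\label{thm:blossom}
For every $c\in\ZZ^m$, the maximum weight $\nu(c)$ of a matching is equal to the optimal
value of the following problem:
\begin{eqnarray*}
\mbox{\rm(BS)}\quad{\rm Min.}&&b(\DD)\\
{\rm s.t.}&&w_k(\DD)\ge c_k\quad(k\in[m]),\\
&&\DD:\mbox{blossom system}.
\end{eqnarray*}
The minimum is attained by a system with $|{\cal B}|<2m$ in which every $F_\beta$ is spanned
by some of the input vectors $a_k,b_k$.
\end{Thm}

Such a system is described by $n^2$ field elements and $O(mn)$ integers, and its feasibility
can be checked with polynomially many field operations. So the theorem is a good
characterization when field operations have unit cost.
We do not bound the bit size of the flag $y$ over $\mathbb{Q}$.

\begin{proof}
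For a weighted flag $\mu$ with basis matrix $Q=(q_1\ \cdots\ q_n)$, define the frame
$P_\mu:=(t^{-\mu})Q^{-1}$. Another basis for the same weighted flag changes $P_\mu$ by a
biproper factor on the left. For a nonzero multivector $\omega=\sum_J\lambda_Jq_J$ over
$\KK$, put
\[
\mu(\omega):=\min\Bigl\{\sum_{i\in J}\mu_i\Bigm|\lambda_J\ne0\Bigr\}
=-\deg (P_\mu)_*\omega ,
\]
and put $\mu(0):=+\infty$.
By choosing the basis to contain a basis of $H_k$, we see that $\mu(a_k\wedge b_k)=\mu(H_k)$.
Hence $P_\mu$ covers $k$ if and only if $\mu(H_k)\ge c_k$.

Let $\DD$ be feasible for BS. The frames $I$, $P_y$, and $P_{\mu_\beta}$
$(\beta\in{\cal B})$ form a feasible tree for ST. We have $\dist(I,P_y)\le\sum_iy_i$.
Computing in a common basis, we also have
$\dist(P_\mu,P_{\mu*(F,z)})=z(\dim F-1)/2$ for odd-dimensional $F$.
Thus $\nu(c)\le b(\DD)$.

For the converse, we run the construction of Section~\ref{subsub:proof}, and make its
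choices so that every frame has the form $P_\mu$.

{\em Vertex steps.} Grade $\KK^n$ by giving $e_i$ the weight $\mu_i$.
Each $\lc (P_\mu)_*B_M$ is homogeneous for this grading. By (\ref{eqn:sigma}),
$U\cap\KK^n$ is the common annihilator of some of these multivectors, and so it is a graded
subspace. Hence in Lemma~\ref{lem:vertex} we can take $v$ homogeneous, and $S$ commuting
with $(t^{-\mu})$. Then $RP_\mu=(t^{-\mu-e_i})(QS^{-1})^{-1}$, so the step changes the basis
and raises one weight by one.
All vertex steps precede the other operations. They lead to a frame $P_y$ with
$y_i\in\ZZ_+$, and the number of steps is $\sum_iy_i$.

{\em Blossom steps.} Suppose that a blossom step is due at $(E,P_\mu)$. Fix $k\in E$, and take
$h_k:=t^{\mu(b_k)}P_\mu b_k$. Call a matching $M\subseteq E$ {\em good for $\mu$} if
\[
c(M)-\mu(\omega_M)=\varphi_E(P_\mu),\qquad
\mu(b_k\wedge\omega_M)=\mu(b_k)+\mu(\omega_M).
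\]
These are exactly the sets $M$ for which $x^M$ occurs in $\bar h_k\wedge\sigma$, and its
coefficient is then $\lc (P_\mu)_*(b_k\wedge\omega_M)$.
By Lemma~\ref{lem:blossom}~(1), a good matching exists, and for every good $M$ this
coefficient is the exterior product of a basis of $W$. In particular $|M|=p$.

Take a good $M$, and put $F:=\langle b_k\rangle+\sum_{j\in M}H_j$.
Choose the basis of $\mu$ so that $F=\langle q_1,\ldots,q_{2p+1}\rangle$.
Then $b_k\wedge\omega_M$ is a multiple of $q_1\wedge\cdots\wedge q_{2p+1}$, and hence
$W=\langle e_1,\ldots,e_{2p+1}\rangle$.
So we may take $T=I$ in Lemma~\ref{lem:blossom}~(2). The new frame is $P_{\mu'}$ with
$\mu':=\mu*(F,1)$.

For $\omega$ in the $j$-th exterior power of $F$, we have $\mu'(\omega)=\mu(\omega)+j/2$.
Since $\varphi_E(P_{\mu'})=\varphi_E(P_\mu)-p$, the matching $M$ is also good for $\mu'$.
Therefore, if the next operation is again a blossom step, we can use the same $F$.
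A maximal run of $z$ consecutive blossom steps thus leads from $\mu$ to $\mu*(F,z)$, and has
length $z(\dim F-1)/2$.

Let these runs be the nodes of ${\cal B}$. The parent of a run is the run that produced its
initial frame, and the runs starting at $P_y$ are the roots. The resulting system $\DD$ is feasible.
Each vertex step lowered $\varphi_{[m]}$ by at least one, and the tree below $P_y$ has length at
most $\varphi_{[m]}(P_y)$. Hence $b(\DD)\le\varphi_{[m]}(I)=\nu(c)$.
The index sets $E$ of the runs are distinct and nonempty, and form a laminar family on $[m]$.
So there are fewer than $2m$ of them.
\end{proof}

\subsubsection{Relation to previous formulas}
The known dual solutions appear as special blossom systems.

For a graph, the lines are $\langle e_u,e_v\rangle$. Take $y$ with basis $e_1,\ldots,e_n$, and
let the $F_\beta$ be the coordinate subspaces of a laminar family of odd vertex sets.
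If $\beta$ is the smallest of these sets containing $u$ and $v$, then
$\mu_\beta(\langle e_u,e_v\rangle)=y_u+y_v+\sum_{\beta'\supseteq\beta}z_{\beta'}$.
This gives the dual solutions of Edmonds~\cite{Edmonds65} and Cunningham--Marsh~\cite{CM}.

For $c=\one$, let $y$ have weight $1$ on a subspace $X$ and weight $0$ on a complement.
Let every $\beta$ be a root with $z_\beta=1$ and $F_\beta\cap X=\{0\}$.
Then $w_k\geq1$ for each line that meets $X$ or lies in some $X+F_\beta$.
The value $\dim X+\sum_\beta(\dim F_\beta-1)/2$ is Lov\'asz's bound~\cite{Lovasz80}.

If we omit the forest and allow $y$ to have arbitrary nonnegative half-integral weights, we
obtain the formula of \cite{HIOS} for fractional matroid matching, written for the orthogonal flag.

\section{Applications}\label{sec:applications}

\subsection{The matroid parity polytope}
\begin{Thm}\label{thm:polytope}
For every family ${\cal H}$ of lines over any field,
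\[
MP({\cal H})=\Bigl\{\xi\in\RR^m_+\Bigm|\sum_{k=1}^mw_k(\DD)\,\xi_k\le b(\DD)
\ \mbox{ for all blossom systems }\DD\Bigr\}.
\]
Suppose that there is a matching of size $\ell\geq 1$. Then the convex hull of all such matchings is
obtained by adding the equation $\one^\top\xi=\ell$, and for $c\in\ZZ^m$,
\begin{equation}\label{eqn:card}
\max_{M:\ {\rm matching},\ |M|=\ell}c(M)
=\min\{b(\DD)+\gamma\ell\mid\gamma\in\ZZ,\ w(\DD)+\gamma\one\ge c\}.
\end{equation}
\end{Thm}
The case $\ell=n/2$ gives the polytope of parity bases.
\begin{proof}
Each inequality is valid, by Theorem~\ref{thm:blossom} with $c=w(\DD)$.
Conversely, let $\xi\ge0$ satisfy all of them, and let $c\in\ZZ^m$.
For an optimal $\DD$ in BS,
\[
c^\top\xi\le w(\DD)^\top\xi\le b(\DD)=\nu(c).
\]
Hence no rational hyperplane separates $\xi$ from the rational polytope $MP({\cal H})$, and
$\xi\in MP({\cal H})$.

Let $\nu_\ell(c)$ be the left-hand side of (\ref{eqn:card}). It is at most the right-hand side
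by the validity of the inequalities.
Write $A[c]$ as in (\ref{eqn:smith}). The part of $\exp A[c]$ in the $2\ell$-th exterior power
has degree $\nu_\ell(c)=\sum_{j\le\ell}\deg s_j$. For $\gamma:=\deg s_\ell$,
Lemma~\ref{lem:normal}~(1) applied to $t^{-\gamma}A[c]$ gives
\[
\nu(c-\gamma\one)=\sum_j\max\{\deg s_j-\gamma,\,0\}=\nu_\ell(c)-\gamma\ell .
\]
Now (\ref{eqn:card}) follows from Theorem~\ref{thm:blossom} for $c-\gamma\one$.
Also, every $\xi\in MP({\cal H})$ with $\one^\top\xi=\ell$ satisfies
$c^\top\xi\le\nu(c-\gamma\one)+\gamma\ell=\nu_\ell(c)$ for all $c\in\ZZ^m$.
So $\xi$ lies in the convex hull of the matchings of size $\ell$.
\end{proof}

\subsection{Facets with large coefficients}
For graphs, a dual solution is a sum of vertex inequalities and odd-set inequalities with
coefficients $0$ and $1$. One may ask whether blossom systems decompose in the same way into
inequalities with small coefficients. They do not.
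Define the Fibonacci numbers by $\Phi_0=\Phi_1:=1$ and $\Phi_{j+1}:=\Phi_j+\Phi_{j-1}$.

\begin{Thm}\label{thm:facet}
For every $N\ge2$ and every field $\KK$, there is a family ${\cal H}$ of $4N-2$ lines in
$\KK^{4N}$ such that $MP({\cal H})$ has a facet with two positive coefficients of ratio at
least $\Phi_{N-1}$. Each $a_k$ and $b_k$ is a unit vector or a difference of two unit vectors,
so the underlying matroid is graphic.
\end{Thm}
\begin{proof}
Name the unit vectors $r_j,r'_j$ $(0\le j\le N)$ and $v_j,v'_j$ $(1\le j<N)$.
Take the following lines and weights:
\[
\begin{array}{lll}
O_j:=\langle r_j,\ r'_j\rangle, & c(O_j):=\Phi_j & (0\le j\le N),\\[2pt]
X_j:=\langle v_j-r_{j-1},\ v'_j\rangle, & c(X_j):=\Phi_{j-1} & (1\le j<N),\\[2pt]
Y_j:=\langle v_j,\ r_j\rangle, & c(Y_j):=\Phi_{j+1} & (1\le j<N),\\[2pt]
Z_j:=\langle v'_j,\ r_j-r_{j+1}\rangle, & c(Z_j):=\Phi_{j+1} & (1\le j<N).
\end{array}
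\]
Let $y$ give weight $\Phi_j$ to $r_j$, and weight $0$ to the other unit vectors.
For $1\le j<N$, take a root $j$ with $F_j:=\langle v_j,v'_j,r_j\rangle$ and
$z_j:=\Phi_{j-1}$. In the weighted flag $\mu_j$, the vectors $v_j,v'_j,r_{j-1}$ have weight $z_j/2$, and
$r_j,r_{j+1}$ have weight $\Phi_j+z_j/2$. Hence $\mu_j(X_j)=\Phi_{j-1}$ and
$\mu_j(Y_j)=\mu_j(Z_j)=\Phi_{j+1}$. Also $y(O_j)=\Phi_j$.
So this system is feasible for BS, and its value is $\sum_j\Phi_j+\sum_jz_j$.

The matching $M_0$ consisting of all $O_j$ and all $X_j$ attains this value, and so it is optimal.
For each $j$ with $1\le j<N$, the following four sets are matchings of the same weight:
\[
\begin{array}{ll}
M_0-X_j-O_j+Y_j, & M_0-X_j-O_j+Z_j,\\[2pt]
M_0-O_{j-1}-O_j+Y_j,\qquad & M_0-X_j-O_j-O_{j+1}+Y_j+Z_j .
\end{array}
\]
To check independence, discard the vectors that contain a coordinate used nowhere else.
What remains is triangular in each case.

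The polytope $MP({\cal H})$ is full-dimensional, and $c$ is a nonnegative combination of the
outer normals of the facets containing the face on which $c$ is maximized.
Since $c(O_1)>0$, one of these normals $w$ has $w(O_1)>0$.
This facet is not a nonnegativity constraint. As subsets of matchings are matchings,
it follows that $w\ge0$. All the matchings above have the same $w$-weight. Hence
\begin{gather*}
w(Y_j)=w(Z_j)=w(X_j)+w(O_j)=w(O_{j-1})+w(O_j),\\
w(Y_j)+w(Z_j)=w(X_j)+w(O_j)+w(O_{j+1}).
\end{gather*}
It follows that $w(O_{j+1})=w(O_j)+w(O_{j-1})$ for $1\le j<N$.
Together with $w(O_0)\ge0$, this gives $w(O_N)\ge\Phi_{N-1}\,w(O_1)$.
\end{proof}

\end{document}
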